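\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\NE}{\operatorname{NE}}
\newcommand{\Nef}{\operatorname{Nef}}
\newcommand{\Eff}{\operatorname{Eff}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cR}{{\mathcal R}}

\begin{document}
\title{The Picard number of Fano varieties without small contractions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fano varieties, Picard number, Mori theory}
\subjclass{14J45, 14E30, 52B05}
\maketitle

{\bf R\'esum\'e:} Le nombre de Picard d'une vari\'et\'e de Fano lisse sans petite contraction est major\'e par un polyn\^ome en sa dimension. Il en va de m\^eme pour les vari\'et\'es de Fano $\QQ$-factorielles klt, lisses en codimension deux.

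\bigskip

{\bf Abstract:} The Picard number of a Fano manifold without small contractions is bounded by a polynomial in its dimension. The same is true for $\QQ$-factorial klt Fano varieties which are smooth in codimension two.

\section*{Introduction}

Complex Fano manifolds of dimension $n$ form finitely many families \cite{KMM92}, and their Picard number $\rho$ is expected to be at most $9n/2$ (see \cite{Cas22}, Remark 9). This is known for $n\leq 4$ \cite{MM81,Cas24}, but to our knowledge no bound polynomial in $n$ has been proved. An elementary contraction of a Fano variety is of fibre type, divisorial or small. We obtain a polynomial bound when only the first two types occur.

\begin{theo}\label{main}
Let $X$ be a $\QQ$-factorial klt complex Fano variety of dimension $n\geq 2$ which is smooth in codimension two (for instance smooth, or terminal). If no elementary contraction of $X$ is small, then
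$$\rho(X)\leq (128\,n)^{49}.$$
\end{theo}

This falls short of the conjecture: we do not treat varieties with a small contraction, and the exponent, which we have not tried to optimize, is far from $1$. In the singular class considered here the hypothesis on small contractions cannot be removed, even for $n=3$ (Lemma \ref{toric}). The varieties of Theorem \ref{main} include all weighted projective spaces of dimension at least three with pairwise coprime weights. They do not form a bounded family, so even the existence of a bound does not follow from \cite{Bir21}.

The closest earlier result is due to Nikulin \cite{Nik94}: a terminal $\QQ$-factorial Fano threefold with no small contraction, and with no fibration onto a curve or a surface, has $\rho\leq 7$. His diagram method is formulated in any dimension, but it requires a simple nef polytope and certain local estimates, which he establishes for these threefolds. Theorem \ref{main} allows all dimensions and all fibrations. Smooth Fano fourfolds without small contractions and with large Picard number are described in \cite{Cas24,Cas25}. In arbitrary dimension one knows that $\rho\leq 2n$ for toric Fano manifolds \cite{Cas06}, that $\rho\leq n$ for Fano manifolds of pseudoindex at least two \cite{OAI26}, and that $\rho(X)\leq\rho(D)+8$ for every prime divisor $D$ in a Fano manifold $X$ \cite{Cas12}.

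We borrow from \cite{Nik94} the oriented graph of extremal rays and the plan of confronting local estimates with a count of faces. Our local estimate uses a dichotomy from \cite{BCW02}: a fibre of an extremal contraction which meets a divisor meets it along a curve, unless the fibre is itself a curve, and then the contraction is explicit. We combine it with chains of extremal curves, as in \cite{Wis91,BCDD03}. Faces are counted by applying the hard Lefschetz theorem to a subcomplex of a polytope, an idea of Kalai \cite{Kal91} (see also \cite{Adi18}).

In terms of linear systems, the theorem has the following consequence.

\begin{cor}
A Fano manifold of dimension $n\geq 2$ with $\rho>(128\,n)^{49}$ carries a linear system which has no fixed component and is not nef.
\end{cor}

\begin{proof}
There is a small elementary contraction $\varphi:X\to Y$. Let $A$ and $H$ be ample on $X$ and $Y$. For $m\gg0$ the base locus of $|m\varphi^*H-A|$ lies in the exceptional locus of $\varphi$, and this system is negative on the contracted curves.
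\end{proof}

\section{Preliminaries}

Except in Lemma \ref{toric}, $X$ is as in Theorem \ref{main} and $\rho=\rho(X)$. We write $\langle\cdot\rangle$ for the real linear span and $\Eff(X)$ for the pseudoeffective cone. By the cone and base point free theorems \cite{KM98}, $\NE(X)\subset N_1(X)$ is rational polyhedral and nef divisors are semiample. Every face $F$ of $\NE(X)$ has a contraction $\varphi_F$, and $\ker(\varphi_F)_*=\langle F\rangle$. We denote by $F(z)$ the smallest face containing $z\in\NE(X)$. A class in $N_1(X)$ is {\em movable} if it is nonnegative on $\Eff(X)$. Movable classes lie in $\NE(X)$.

A {\em ray} means an extremal ray $R$ of $\NE(X)$, and $C_R$ denotes a curve spanning it. If $R$ is divisorial, its exceptional prime divisor $E_R$ satisfies $E_R\cdot R<0$. Let $\cE$ be the finite set of these divisors. Different rays may have the same divisor. As no ray is small, {\em a prime divisor $D$ is negative on a ray $R$ only if $R$ is divisorial and $D=E_R$}.

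A divisorial ray is {\em thin} if $\dim\varphi_R(E_R)=n-2$. We then take for $C_R$ a general fibre of $E_R\to\varphi_R(E_R)$. The preimage under $\varphi_R$ of the intersection of $n-2$ general very ample divisors is a smooth surface avoiding the singular locus of $X$. On this surface $\varphi_R$ is birational and $K$-negative, so $C_R$ is a $(-1)$-curve. Hence
\begin{equation}\label{thin}
E_R\cdot C_R=-1,\qquad D\cdot C_R\in\ZZ\ \text{ for every prime divisor }D.
\end{equation}

For a set $S$ of divisorial rays put $e(S)=\{E_R\mid R\in S\}$. We call $S$ {\em negative} if the divisors $E_R$, $R\in S$, are distinct and some combination of them with positive coefficients is negative on every ray of $S$. This says that $(-E_R\cdot C_{R'})$ is a nonsingular M-matrix. Equivalently, every element of $e(S)$ is negative on one and the same positive combination of the $C_R$. The inverse matrix then has nonnegative entries, and subsets of $S$ are negative (\cite{BP94}, Chapter 6).

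For divisorial rays, draw an arrow $R\to R'$ if $E_{R'}\cdot R>0$. If $S$ is negative and $D\in e(S)$, let $S(D)$ consist of the ray of $S$ with divisor $D$ and of all rays reached from it by oriented paths in $S$. Define two classes:
\begin{enumerate}
\item[$\bullet$] $w_{S,D}\in\langle S\rangle$ has intersection $-1$ with $D$ and $0$ with the rest of $e(S)$. It is a nonnegative combination of the rays of $S(D)$.
\item[$\bullet$] For $z\in N_1(X)$, $z^S$ is the class in $z+\langle S\rangle$ orthogonal to $e(S)$. Thus
\begin{equation}\label{proj}
z^S=z+\sum_{D\in e(S)}(D\cdot z)\,w_{S,D}.
\end{equation}
\end{enumerate}
For the assertion on $w_{S,D}$, solve the equations in the negative set $S(D)$, and note that the other divisors of $e(S)$ vanish on $S(D)$.

Next, let $W$ be $X$ or the normalization of a prime divisor, with its map $\nu:W\to X$, and let $\cG$ be a set of faces of $\NE(X)$. Two points of $W$ are {\em $\cG$-equivalent} if they are joined by a chain of curves, each contracted by some $\varphi_F\circ\nu$ with $F\in\cG$. By the quotient theorem (\cite{Cam04}; \cite{Kol96}, IV.4.16), the classes of very general points are the fibres of a proper morphism defined on a dense open subset of $W$. We call them {\em general classes}. They are projective, and irreducible since $W$ is normal.

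\begin{lemm}\label{chains}
\begin{enumerate}
\item[a)] There is a subset $\cG_0\subset\cG$ with at most $\dim W$ elements such that the images in $X$ of the curves of a general $\cG$-class lie numerically in $\sum_{F\in\cG_0}\langle F\rangle$.
\item[b)] If $\gamma$ is movable and $D$ is a prime divisor with $D\cdot\gamma>0$, then $D$ meets every fibre of $\varphi_{F(\gamma)}$.
\item[c)] Let $\gamma_1,\dots,\gamma_k$ be movable classes and $D_1,\dots,D_k$ effective $\QQ$-divisors. If $D_j\cdot\gamma_j>0$ for all $j$ and $D_j$ vanishes on $F(\gamma_i)$ for $i<j$, then $k\leq n$.
\end{enumerate}
\end{lemm}

\begin{proof}
a) Suppose that the curves of a closed set $Y\subset X$ lie numerically in a subspace $\Lambda$. A curve of $\varphi_F^{-1}(\varphi_F(Y))$ is contracted by $\varphi_F$ or has the same image as a curve of $Y$, so it lies in $\Lambda+\langle F\rangle$. The image of a $\cG$-class is contained in a countable union of closed sets obtained from a point by repeating this operation. Its curves therefore lie in $\sum_{F\in\cG}\langle F\rangle$.

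Now build $\cG_0$ by adding one face at a time, as long as the dimension of the general class can be increased. At the end, a general $\cG_0$-class is saturated for each face of $\cG$, so it is a $\cG$-class.

b) Otherwise $D\leq\varphi_{F(\gamma)}^*H$ for some effective Cartier divisor $H$, and $D\cdot\gamma\leq0$.

c) By b), a general fibre of $\varphi_{F(\gamma_j)}$ meets the support of $D_j$ without being contained in it. So it contains a curve on which $D_j$ is positive. No such curve lies in a class for $\{F(\gamma_i)\mid i<j\}$. Adding $F(\gamma_j)$ thus increases the dimension of the general class in $X$.
\end{proof}

The following examples show that Theorem \ref{main} fails when small contractions are allowed.

\begin{lemm}\label{toric}
For every $m\geq2$ there is a $\QQ$-factorial toric Fano threefold with isolated singularities and Picard number $2m+1$.
\end{lemm}

\begin{proof}
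The points $(i^2-1,i)$, $|i|\leq m$, and $(m^2,1)$ are the vertices of a convex polygon whose interior contains $(0,0)$ and $(-2/3,0)$. Place it at height $1$ in $\RR^3$ and add the points $(0,0,-1)$ and $(-1,0,2)$. We get a bipyramid with $2m+4$ vertices and with the origin in its interior. For consecutive vertices $p,p'$ of the polygon, the vectors $p-p'$, $p$ and $2p+(1,0)$ are primitive. Hence the cone over each edge of the bipyramid is unimodular, and the fan over its faces defines the required threefold.
\end{proof}

\section{Preparatory results}

We first need the Zariski decomposition and its chambers. The arguments follow \cite{Bau09,BKS04,Bou04}.

A subset $\tau\subset\cE$ is an {\em exceptional family} if no nonzero effective combination of its elements is nef. We then put
$$\lk(\tau)=\{D\in\cE\setminus\tau\mid\tau\cup\{D\}\text{ is exceptional}\},\qquad \cC_\tau=\NE(X)\cap\tau^\perp.$$
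The dual cone of $\cC_\tau$ is $\Nef(X)+\langle\tau\rangle$, so each face of $\cC_\tau$ is cut out by a nef $\QQ$-divisor.

A face $G$ of $\NE(X)$, possibly zero, is {\em divisorial} if its rays are divisorial, the set $e(G)$ of their divisors has exactly $\dim G$ elements, and some combination $Z_G$ of $e(G)$ with positive coefficients is negative on $G\setminus\{0\}$. Then $\varphi_G$ is birational. A {\em frame} of $G$ is a set $S$ containing one ray of $G$ for each divisor of $e(G)$. Any frame is negative and is a basis of $\langle G\rangle$. Intersecting with the classes $w_{S,D}$ shows that $e(G)$ is exceptional. The {\em chamber} of $G$ is
$$\Sigma_G=(\Nef(X)\cap G^\perp)+\cone(e(G)).$$

\begin{lemm}\label{zariski}
The cone $\Eff(X)$ is polyhedral and is the union of the chambers. Moreover, let $\tau$ be an exceptional family.
\begin{enumerate}
\item[a)] The elements of $\tau$ are linearly independent and span a face of $\Eff(X)$, which contains no other element of $\cE$.
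\item[b)] For each face $\cF$ of $\cC_\tau$ there is a class $Q\in\Eff(X)$, vanishing on $\cF$, with the following property. If $Q\in\Sigma_G$ and $S$ is a frame of $G$, then $\tau\subset e(S)$, and $w_{S,D}\in\cF$ for all $D\in e(S)\setminus\tau$. In particular, some frame satisfies $\tau\subset e(S)$.
\item[c)] An extremal ray of $\cC_\tau$ is either movable, or spanned by some $w_{S,D}$, where $S$ is a frame, $\tau\subset e(S)$ and $D\in e(S)\setminus\tau$.
\end{enumerate}
\end{lemm}

\begin{proof}
Prime divisors outside $\cE$ are nef, so $\Eff(X)=\Nef(X)+\cone(\cE)$. For $Q\in\Eff(X)$, consider the vectors $b\in\RR_{\geq0}^{\cE}$ such that $Q-\sum b_EE$ is nef. They form a closed set. It is stable under coordinatewise minimum, because at most one element of $\cE$ is negative on a given ray. So it has a least element $b(Q)$.

Suppose that $Q$ is big and general. Put $b=b(Q)$, $P=Q-\sum b_EE$, $G=\NE(X)\cap P^\perp$, and let $\eta$ be the support of $b$. By minimality, each element of $\eta$ is the divisor of a ray of $G$. Choose one such ray for each, forming a set $S$. Write $Q=A+\sum b'_EE$ with $A$ ample and $b'\geq0$, so that $b'\geq b$. If $R\subset G$ is a ray with $E_R\in\eta$, then
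$$\sum_{E\in\eta}(b'_E-b_E)E\cdot C_R\leq(P-A)\cdot C_R<0.$$
Thus $S$ is negative and $\dim G\geq|\eta|$. On the other hand $Q$ lies in $G^\perp+\langle\eta\rangle$, one of finitely many subspaces. As $Q$ is general, $\dim G=|\eta|$. If a ray $R\subset G$ were nonnegative on all of $\eta$, then $C_R^S=0$ and \eqref{proj} would give $-C_R\in\NE(X)$. Hence $G$ is divisorial, $e(G)=\eta$ and $Q\in\Sigma_G$. The chambers are closed and finite in number, so they cover $\Eff(X)$.

a) If $c\geq0$ is supported on $\tau$, then $b(\sum c_EE)=c$, since $\tau$ is exceptional. This gives the independence. Suppose that $\sum c_EE=Q_1+Q_2$ with $Q_i\in\Eff(X)$. Then $b(Q_1)+b(Q_2)\geq c$. Since $\Eff(X)$ contains no line, equality holds and $Q_i=\sum b(Q_i)_EE$. So $Q_i\in\cone(\tau)$. Finally, a divisor of $\cE\setminus\tau$ is negative on a ray on which $\cone(\tau)$ is nonnegative.

b) Let $Q_0$ be a nef class cutting out $\cF$, and put $Q=Q_0+t\sum_{E\in\tau}E$. For $E_0\in\tau$, the class $\sum_{E\in\tau}E$ is not in the closed cone $\Nef(X)+\cone(\cE\setminus\{E_0\})$. Neither is $Q$, if $t\gg0$. Thus $Q\in\Sigma_G$ forces $\tau\subset e(G)$. For $D\in e(S)\setminus\tau$ we have $w_{S,D}\in\cC_\tau$ and $Q_0\cdot w_{S,D}=Q\cdot w_{S,D}\leq0$, so $w_{S,D}\in\cF$.

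c) Let $w$ span an extremal ray which is not movable, and choose $D'\in\cE$ with $D'\cdot w<0$. Take $Q$ as in b) for this ray. For small $\varepsilon>0$, the class $Q+\varepsilon D'$ lies in a chamber $\Sigma_G$ containing $Q$. It is negative on $w$, so $e(G)\neq\tau$, and b) concludes.
\end{proof}

We come to the local estimate. A ray $R$ is {\em transverse} to $D\in\cE$ if it is thin and $D\cdot R>0$. Let $\cG(D)$ be the set of divisorial rays lying on an oriented path which starts at a ray with divisor $D$ and contains no ray transverse to $D$. Put $\Lambda(D)=\langle\cG(D)\rangle$.

\begin{prop}\label{local}
\begin{enumerate}
\item[a)] For every $D\in\cE$ we have $\dim\Lambda(D)\leq n-1$.
\item[b)] Let $S$ be negative and $D\in e(S)$. There is a divisor $D_*\in e(S(D))$, called a {\em root} of $S(D)$, such that $S(D)=S(D_*)\subset\cG(D_*)$.
\end{enumerate}
In particular, each ray of a negative set $S$ is nonzero on at most $n-1$ elements of $e(S)$.
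\end{prop}

\begin{proof}
a) Let $\nu:W\to D$ be the normalization, and let $R$ be a divisorial ray not transverse to $D$. We claim that every point of $\nu^{-1}(E_R)$ lies on a curve contracted by $\varphi_R\circ\nu$. This is clear if $E_R=D$. Otherwise $\nu^{-1}(E_R)$ is empty or of pure dimension $n-2$, since $E_R$ is $\QQ$-Cartier. It then suffices to see that $\dim\varphi_R(D\cap E_R)\leq n-3$. If $R$ is not thin, this holds by definition. If $R$ is thin, then $D\cdot R=0$, so $D$ misses the general fibre of $E_R\to\varphi_R(E_R)$. This proves the claim.

Let $\Gamma\subset W$ be a general $\cG(D)$-class. It contains a curve of each ray with divisor $D$. Suppose that it contains a curve of $R$, and that $R\to R'$ with $R'\in\cG(D)$. This curve meets $\nu^{-1}(E_{R'})$, so by the claim $\Gamma$ contains a curve of $R'$. Hence $\Gamma$ contains a curve of every ray of $\cG(D)$, and Lemma \ref{chains} a) applies.

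b) Let $\sum_{R\in S}p_RE_R$, with $p_R>0$, be negative on $S$, and let $R_0\in S$ have divisor $D$. Among the rays of $S(D)$ from which $R_0$ can be reached in $S$, including $R_0$, choose $R_*$ with $p_{R_*}$ maximal. Put $D_*=E_{R_*}$, so that $S(D_*)=S(D)$. Suppose that $R\in S(D)$ is transverse to $D_*$. Then $R\to R_*$, so $R_0$ can be reached from $R$. But \eqref{thin} gives
$$p_R>\sum_{R'\neq R}p_{R'}\,E_{R'}\cdot C_R\geq p_{R_*},$$
a contradiction. Thus $S(D)\subset\cG(D_*)$.

The rays of $S$ are independent, so $|S(D)|\leq n-1$. This gives the last assertion.
\end{proof}

The next lemma is the global ingredient.

\begin{lemm}\label{link}
\begin{enumerate}
\item[a)] Every exceptional family satisfies $|\lk(\tau)|\geq\rho-|\tau|-n$.
\item[b)] Some exceptional family $\tau_0$ satisfies $|\tau_0|\leq3\rho/4$ and $|\lk(\tau_0)|\leq256\rho$.
\end{enumerate}
\end{lemm}

\begin{proof}
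a) Let $\sigma\supset\tau$ be a maximal exceptional family. By Lemma \ref{zariski} c), $\cC_\sigma$ consists of movable classes. It is therefore the face of the movable cone dual to $\cone(\sigma)$, and has dimension $k=\rho-|\sigma|$. Take a flag of faces $0=\cF_0\subsetneq\dots\subsetneq\cF_k=\cC_\sigma$. Choose $\gamma_j$ in the relative interior of $\cF_j$, and a nef effective $\QQ$-divisor $D_j$ cutting out $\cF_{j-1}$. Being nef, $D_j$ vanishes on $F(\gamma_i)$ for $i<j$. Lemma \ref{chains} c) gives $k\leq n$, and $\sigma\setminus\tau\subset\lk(\tau)$.

b) We may assume $\rho\geq2$. By Lemma \ref{zariski} a), the exceptional families form a simplicial subcomplex $\Delta$ of the boundary of a polytope of dimension $m=\rho-1$, a cross-section of $\Eff(X)$. A small perturbation of the vertices makes this polytope rational and simplicial, and preserves the faces which are simplices.

By Stanley's theorem \cite{Sta80}, the face ring of such a polytope has linear forms $\theta_1,\dots,\theta_m,\omega$ such that, modulo the $\theta_i$, multiplication by $\omega$ is surjective from degree $j$ to degree $j+1$ for all $j\geq\lfloor m/2\rfloor$. This surjectivity passes to the quotient $A=\RR[\Delta]/(\theta_1,\dots,\theta_m)$.

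Let $f_j$ be the number of exceptional families with $j$ elements, and put $f=\max_{j\leq m/2}f_j$. The ring $A$ is spanned by squarefree monomials (\cite{Sta96}, III.2.4), so $\dim A_j\leq f_j$. By the surjectivity, $\dim A_j\leq f$ for every $j$. A homogeneous basis of $A$ lifts to generators of $\RR[\Delta]$ over $\RR[\theta_1,\dots,\theta_m]$. For $k=\lfloor3\rho/4\rfloor+1\leq\rho$ we obtain
$$f_k\leq\dim\RR[\Delta]_k\leq\binom{m+k}{k}f\leq4^{\rho}f.$$
Now $(j+1)f_{j+1}=\sum_{|\tau|=j}|\lk(\tau)|$. If b) failed, we would have $f_{j+1}>256f_j$ for all $j<k$. As $k-\lfloor m/2\rfloor\geq\rho/4$, this would give $f_k>256^{\rho/4}f=4^\rho f$.
\end{proof}

\medskip

Here is the plan for the rest of the argument. We enlarge $\tau_0$ until every remaining divisor interacts with a number of others bounded by a polynomial in $n$. To most remaining divisors we then attach a fibration on whose fibres almost all the others are numerically trivial. If $\rho$ is large, this produces more fibrations than Lemma \ref{chains} c) allows. Put
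$$L=2^{52}n^8.$$

\begin{prop}\label{choice}
There is an exceptional family $\tau$ with $|\tau|\leq7\rho/8$ such that $U=\tau\cup\lk(\tau)$ has at most $257\rho$ elements and the following holds. For $z\in N_1(X)$ put $\supp z=\{D\in U\mid D\cdot z\neq0\}$. Then each $D\in U$ belongs to a set $V(D)\subset U$ with $|V(D)|\leq L$, which contains $\supp C_R$ in both of the following cases:
\begin{enumerate}
\item[(i)] $R\in S(D)$ for a frame $S$ with $\tau\cup\{D\}\subset e(S)$;
\item[(ii)] $E_R=D$ and $R$ is nonzero on at most $n$ elements of $\tau$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $\tau_0$ from Lemma \ref{link} and put $U_0=\tau_0\cup\lk(\tau_0)$, so that $|U_0|\leq257\rho$. Starting from $\tau=\tau_0$, we shall repeatedly add to $\tau$ an element of its current link. We always have $\tau\cup\lk(\tau)\subset U_0$.

Call a class of $N_1(X)$ {\em light} if it is nonzero on at most $n$ elements of the current $\tau$. For $D\in U_0$, let $O(D)$ be the set of elements of $\lk(\tau)$ which are nonzero on some light class of $\Lambda(D)$. These sets can only shrink as $\tau$ grows.

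\begin{enumerate}
\item[$\bullet$] {\em For a given $D$, at most $n^2$ of the added divisors belong to $O(D)$ at the moment when they are added.} We distribute these divisors into $n+1$ boxes, so that those in each box are independent as linear forms on $\Lambda(D)$. To place a new one, choose a light class $z\in\Lambda(D)$ on which it is nonzero. There is a box all of whose elements vanish on $z$, and we put the new divisor there. By Proposition \ref{local}, a box holds at most $n-1$ divisors.

\item[$\bullet$] {\em Choice of $\tau$.} Put $K_1=4112\,n^2$. As long as some element of the link belongs to more than $K_1$ of the sets $O(D)$, add it to $\tau$. This takes at most $257\rho n^2/K_1=\rho/16$ steps. Afterwards $\sum_{D\in U_0}|O(D)|\leq256\rho K_1$, so at most $\rho/(16n^2)$ divisors $D$ have $|O(D)|>4096\,n^2K_1$. For each of these in turn, add elements of $O(D)$ until $O(D)$ is empty. This takes at most $\rho/16$ further steps. We fix the resulting $\tau$, which has at most $7\rho/8$ elements.

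Let $O^+(D)$ be the union of the supports of the light classes of $\Lambda(D)$. The span of these classes has a basis of at most $n-1$ light classes, so $|O^+(D)\cap\tau|\leq n^2$. Therefore
$$|O^+(D)|\leq4096\,n^2K_1+n^2\leq K:=2^{25}n^4\qquad(D\in U).$$

\item[$\bullet$] {\em Definition of $V(D)$.} Consider all frames $S$ with $\tau\cup\{D\}\subset e(S)$. They exist by Lemma \ref{zariski} b), they satisfy $e(S)\subset U$, and their rays are light by Proposition \ref{local}. Let $\cR\subset U$ be the set of roots of the corresponding sets $S(D)$, and put
$$V(D)=O^+(D)\cup\bigcup_{B\in\cR}O^+(B).$$
Then (i) and (ii) hold, and (i) gives $D\in V(D)$.

It remains to bound $|\cR|$. For each $B\in\cR$ fix a set $T_B=S(D)$ with root $B$. Let $B,B'\in\cR$. If $B$ is nonzero on a ray of $T_{B'}$, then $B\in O^+(B')$. Suppose instead that $B$ vanishes on $T_{B'}$. Then $B\neq D$, so some ray of $T_B\subset\cG(B)$ is positive on $D$. It has an arrow to the ray of $T_{B'}$ with divisor $D$. No ray of $T_{B'}$ is transverse to $B$, so $T_{B'}\subset\cG(B)$, whence $B'\in O^+(B)$.

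Counting ordered pairs gives $|\cR|^2\leq2K|\cR|$. Thus $|V(D)|\leq(2K+1)K\leq L$.\qedhere
\end{enumerate}
\end{proof}

We keep $\tau$, $U$ and $V$ from now on. For $B\subset U$ and $E\in U$ put
$$V(B)=\bigcup_{D\in B}V(D),\qquad I(E)=\{D\in U\mid E\in V(V(D))\}.$$
Note that $B\subset V(B)$ and $E\in I(E)$. If $S$ is a frame with $\tau\subset e(S)$, then (i) and \eqref{proj} give
\begin{equation}\label{supp}
\supp w_{S,D}\subset V(D),\qquad\supp z^S\subset V(\supp z).
\end{equation}

\begin{prop}\label{fibration}
Let $\gamma\in\tau^\perp$ span an extremal ray of the cone of movable classes, and let $E\in\lk(\tau)$ satisfy $E\cdot\gamma>0$. Let $\cF=F(\gamma)\cap\tau^\perp$ be the smallest face of $\cC_\tau$ containing $\gamma$, and let $\Omega(\gamma)$ be the set of elements of $\lk(\tau)$ which are not identically zero on $F(\gamma)$.
\begin{enumerate}
\item[a)] Every nonzero movable class $w\in\cF$ satisfies $E\in V(\supp w)$.
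\item[b)] If $\cF=\RR_{\geq0}\gamma$, or if no extremal ray of $\cF$ is movable, then
$$|\Omega(\gamma)|\leq2L^2\,|I(E)|.$$
\end{enumerate}
\end{prop}

\begin{proof}
Take $Q$ as in Lemma \ref{zariski} b). It lies on the facet $\Eff(X)\cap\gamma^\perp$, and the chambers containing $Q$ cover a neighbourhood of $Q$ in $\Eff(X)$. So one of them, $\Sigma_G$, meets $\gamma^\perp$ in dimension $\rho-1$. Let $S$ be a frame of $G$ and put $\eta=e(G)$. Then $\tau\subset\eta\subset U$, and no element of $\eta\setminus\tau$ vanishes identically on $\cF$.

Put $\Phi=\Nef(X)\cap G^\perp$, and let $P\in\Phi$ be the pull-back of an ample class by $\varphi_G$. As $P$ is big, $P\cdot\gamma>0$, so $\Phi\cap\gamma^\perp$ has dimension at most $\rho-|\eta|-1$. It follows that $\eta\subset\gamma^\perp$, and that $\Phi\cap\gamma^\perp$ and $\eta$ together span $\gamma^\perp$.

Let $z\in F(\gamma)$. The nef classes of $\Phi\cap\gamma^\perp$ vanish on $z$ and on $S$. So $z^S$ is orthogonal to $\gamma^\perp$, that is, $z^S=c\gamma$. Since $P\cdot z=c\,P\cdot\gamma$, we have $c>0$ when $z\notin G$. By \eqref{supp},
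\begin{equation}\label{key}
z\in F(\gamma)\setminus G\quad\Longrightarrow\quad E\in V(\supp z).
\end{equation}
The effective divisor $Z_G$ is negative on $G\setminus\{0\}$, so $G$ contains no nonzero movable class. This proves a).

For b), split $\Omega(\gamma)$ into the set $\Omega_0$ of its elements which vanish on $\cF$ and the complement $\Omega_1$.

\begin{enumerate}
\item[$\bullet$] {\em We have $\Omega_0\subset I(E)$.} Let $D\in\Omega_0$. Then $D\notin\eta$ and $D\cdot\gamma=0$. As $\gamma$ is in the relative interior of $F(\gamma)$, the divisor $D$ is negative on some ray $R\subset F(\gamma)$. So $D=E_R$ and $R\not\subset G$. By \eqref{proj},
$$z:=C_R^S=C_R+\sum_{R'\in S}c_{R'}C_{R'},\qquad c_{R'}\geq0.$$
This class is a multiple of $\gamma$, so $D\cdot z=0$. Hence $c_{R_1}D\cdot C_{R_1}>0$ for some $R_1\in S$. Put $S'=S\setminus\{R_1\}$. The class $z-c_{R_1}C_{R_1}$ is negative on $D$ and nonpositive on $e(S')$. Add to it a small positive combination of the rays of $S'$ which is negative on every element of $e(S')$. The result shows that $S'\cup\{R\}$ is a negative set.

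By Proposition \ref{local}, $R$ is nonzero on at most $n$ elements of $\eta$, hence of $\tau$. So $\supp C_R\subset V(D)$ by Proposition \ref{choice} (ii), and \eqref{key} gives $D\in I(E)$.

\item[$\bullet$] {\em If $\cF=\RR_{\geq0}\gamma$, then $|\Omega_1|\leq(n+1)L$.} Here each $D\in\Omega_1$ satisfies $D\cdot\gamma>0$. Choose a frame $S_D$ with $\tau\cup\{D\}\subset e(S_D)$ and put $w_D=w_{S_D,D}$. Let $\cG$ consist of $F(\gamma)$ and of the rays of all the sets $S_D(D)$.

By Lemma \ref{chains} b), a general $\cG$-class in $X$ meets every $D\in\Omega_1$. It therefore contains a curve of the ray of $S_D$ with divisor $D$ and, following the arrows, a curve of each ray of $S_D(D)$. By Lemma \ref{chains} a), all the $w_D$ lie in $\langle F(\gamma)\rangle+\Lambda$ for one subspace $\Lambda$ of dimension at most $n$. They also lie in $\tau^\perp$, and $\langle F(\gamma)\rangle\cap\tau^\perp=\langle\cF\rangle$ is a line. So at most $n+1$ of the $w_D$ span them all. Since $D\cdot w_D=-1$, the supports of these classes cover $\Omega_1$. Each has at most $L$ elements by \eqref{supp}.

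\item[$\bullet$] {\em If no extremal ray of $\cF$ is movable, then $\Omega_1\subset V(V(I(E)))$.} Put $B=V(I(E))$. We must show that $\supp w\subset V(B)$ whenever $w$ spans an extremal ray of $\cF$. Suppose first that $w\notin G$. By Lemma \ref{zariski} c) and \eqref{supp}, $\supp w\subset V(D)$ for some $D\in U$. By \eqref{key}, $D\in I(E)$. Thus $\supp w\subset B$.

To treat the case $w\in G$, consider the oriented paths of rays of $G$ whose first ray has its divisor in $B$. Let $\eta_1\subset\eta$ be the set of divisors of the rays on these paths. It contains $B\cap\eta$, and every ray $R\subset G$ with $E_R\in\eta_1$ is the end of such a path. The rays of a shortest such path have distinct divisors, so they belong to a frame of $G$. Hence $\supp C_R\subset V(B)$ by Proposition \ref{choice} (i).

Let $Z'$ be the part of $Z_G$ supported on $\eta\setminus\eta_1$. It vanishes on the rays of $G$ with divisor in $\eta_1$, and it is negative on the other rays of $G$. It also vanishes on the extremal rays of $\cF$ outside $G$, whose supports lie in $B$. Thus $Z'\leq0$ on $\cF$. But $Z'\cdot\gamma=0$ and $\gamma$ is in the relative interior of $\cF$, so $Z'=0$ on $\cF$. A class $w\in\cF\cap G$ is therefore a combination of rays of $G$ with divisor in $\eta_1$, and $\supp w\subset V(B)$.
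\end{enumerate}

In both cases $|\Omega_1|\leq L^2|I(E)|$, and b) follows.
\end{proof}

\section{Proof of the theorem}

Suppose that $\rho>(128\,n)^{49}=2^{343}n^{49}$, and take $\tau$, $U$ and $V$ from Proposition \ref{choice}. By Lemma \ref{link} a),
$$|\lk(\tau)|\geq\rho/8-n\geq\rho/16.$$
Put $h=2^{14}L^3$ and $B=\{E\in U\mid|I(E)|>h\}$. Since $\sum_{E\in U}|I(E)|\leq257\rho L^2$, we have
$$|V(B)|\leq257\rho L^3/h<\rho/32.$$

We construct movable classes $\gamma_1,\dots,\gamma_{n+1}$ and divisors $E_1,\dots,E_{n+1}\in\lk(\tau)$ such that
$$E_j\cdot\gamma_j>0,\qquad|\Omega(\gamma_j)|\leq2hL^2,\qquad E_j\notin\Omega(\gamma_i)\ \text{ for }i<j.$$
Assume that they are constructed for the indices less than $j$, and put $B_j=B\cup\bigcup_{i<j}\Omega(\gamma_i)$. Then
$$|V(B_j)|<\rho/32+2nhL^3=\rho/32+2^{327}n^{49}<\rho/16,$$
so there is a divisor $E\in\lk(\tau)\setminus V(B_j)$. By Lemma \ref{zariski} a), $\cone(\tau)$ is a face of $\Eff(X)$ not containing $E$. Some extremal ray of the movable cone is therefore spanned by a class $\gamma\in\tau^\perp$ with $E\cdot\gamma>0$. Let $\cF$ be the smallest face of $\cC_\tau$ containing $\gamma$. There are two cases.

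\begin{enumerate}
\item[$\bullet$] No extremal ray of $\cF$ is movable. We put $(\gamma_j,E_j)=(\gamma,E)$. Note that $E\notin B_j$, because $B_j\subset V(B_j)$.

\item[$\bullet$] An extremal ray of $\cF$ is spanned by a movable class $w$. The movable classes in $\tau^\perp$ form a face of the movable cone, and this face is contained in $\cC_\tau$. So $w$ is extremal both in $\cC_\tau$ and in the movable cone. By Proposition \ref{fibration} a), there is $D\in\supp w$ with $E\in V(D)$. Then $D\in\lk(\tau)$, $D\cdot w>0$ and $D\notin B_j$. We put $(\gamma_j,E_j)=(w,D)$.
\end{enumerate}

In both cases $E_j\notin B_j$, and Proposition \ref{fibration} b) applies to $(\gamma_j,E_j)$. It gives $|\Omega(\gamma_j)|\leq2hL^2$, which completes the construction.

Each $E_j$ is positive on $\gamma_j$ and vanishes on $F(\gamma_i)$ for $i<j$. As there are $n+1$ such pairs, this contradicts Lemma \ref{chains} c). \qed

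\begin{thebibliography}{BCDD03}

\bibitem[Adi18]{Adi18} K. Adiprasito, {\em Combinatorial Lefschetz theorems beyond positivity}, arXiv:1812.10454.

\bibitem[Bau09]{Bau09} T. Bauer, {\em A simple proof for the existence of Zariski decompositions on surfaces}, J. Algebraic Geom. 18 (2009).

\bibitem[BKS04]{BKS04} T. Bauer, A. K\"uronya, T. Szemberg, {\em Zariski chambers, volumes, and stable base loci}, J. Reine Angew. Math. 576 (2004).

\bibitem[BP94]{BP94} A. Berman, R. J. Plemmons, {\em Nonnegative matrices in the mathematical sciences}, SIAM, 1994.

\bibitem[Bir21]{Bir21} C. Birkar, {\em Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021).

\bibitem[BCW02]{BCW02} L. Bonavero, F. Campana, J. A. Wi\'sniewski, {\em Vari\'et\'es projectives complexes dont l'\'eclat\'ee en un point est de Fano}, arXiv:math/0106047; C. R. Math. Acad. Sci. Paris 334 (2002).

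\bibitem[BCDD03]{BCDD03} L. Bonavero, C. Casagrande, O. Debarre, S. Druel, {\em Sur une conjecture de Mukai}, Comment. Math. Helv. 78 (2003).

\bibitem[Bou04]{Bou04} S. Boucksom, {\em Divisorial Zariski decompositions on compact complex manifolds}, Ann. Sci. \'Ecole Norm. Sup. 37 (2004).

\bibitem[Cam04]{Cam04} F. Campana, {\em Orbifolds, special varieties and classification theory: an appendix}, Ann. Inst. Fourier 54 (2004).

\bibitem[Cas06]{Cas06} C. Casagrande, {\em The number of vertices of a Fano polytope}, Ann. Inst. Fourier 56 (2006).

\bibitem[Cas12]{Cas12} C. Casagrande, {\em On the Picard number of divisors in Fano manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

\bibitem[Cas22]{Cas22} C. Casagrande, {\em The Lefschetz defect of Fano varieties}, arXiv:2207.01240.

\bibitem[Cas24]{Cas24} C. Casagrande, {\em Fano 4-folds with $b_2>12$ are products of surfaces}, Invent. Math. 236 (2024).

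\bibitem[Cas25]{Cas25} C. Casagrande, {\em Towards the classification of Fano 4-folds with $b_2\geq7$}, arXiv:2508.21207.

\bibitem[Kal91]{Kal91} G. Kalai, {\em The diameter of graphs of convex polytopes and $f$-vector theory}, in Applied geometry and discrete mathematics, Amer. Math. Soc., 1991.

\bibitem[Kol96]{Kol96} J. Koll\'ar, {\em Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[KMM92]{KMM92} J. Koll\'ar, Y. Miyaoka, S. Mori, {\em Rational connectedness and boundedness of Fano manifolds}, J. Differential Geom. 36 (1992).

\bibitem[KM98]{KM98} J. Koll\'ar, S. Mori, {\em Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[MM81]{MM81} S. Mori, S. Mukai, {\em Classification of Fano 3-folds with $B_2\geq2$}, Manuscripta Math. 36 (1981).

\bibitem[Nik94]{Nik94} V. V. Nikulin, {\em On the Picard number of Fano 3-folds with terminal singularities}, J. Math. Kyoto Univ. 34 (1994); arXiv:alg-geom/9311007.

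\bibitem[OAI26]{OAI26} OpenAI, {\em The generalized Mukai conjecture}, preprint, September 2026, github.com/openai/math.

\bibitem[Sta80]{Sta80} R. P. Stanley, {\em The number of faces of a simplicial convex polytope}, Adv. Math. 35 (1980).

\bibitem[Sta96]{Sta96} R. P. Stanley, {\em Combinatorics and commutative algebra}, second edition, Birkh\"auser, 1996.

\bibitem[Wis91]{Wis91} J. A. Wi\'sniewski, {\em On contractions of extremal rays of Fano manifolds}, J. Reine Angew. Math. 417 (1991).

\end{thebibliography}
\end{document}
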